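\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[linesnumbered,boxed,noend]{algorithm2e}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{THEOREM}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\T}{\mathsf{T}}

\begin{document}

\title{Characterizing Bounded Border Rank:\\ An Effective Draisma--Kuttler Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A tensor has \emph{border rank} at most $k$ if it is a limit of sums of $k$ pure tensors. Draisma and Kuttler showed that this property is decided by the restrictions of the tensor to a bounded number of factors, and is therefore defined by equations of bounded degree. Their proof gives no value for either bound. We show that $k^2+2k$ factors suffice and that $2k$ are necessary. It follows that equations of degree $2^{O(k^4\log k)}$ suffice, for every format and in every characteristic. We also obtain a randomized fixed-parameter algorithm for border rank that evaluates the tensor at only $O(k^7)$ points, whatever its order and dimensions.
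\end{abstract}

\section{Introduction}

A \emph{tensor} of order $n$ over a field $\F$ is a polynomial $P(x_1,\ldots,x_n)$ that is homogeneous and linear in each of $n$ disjoint \emph{blocks} of variables $x_i=(x_{i,1},\ldots,x_{i,d_i})$. Its \emph{rank} is the least number of products of linear forms $\ell_1(x_1)\cdots\ell_n(x_n)$ over $\F$ that sum to $P$. Its \emph{border rank} is the least $k$ such that, over the algebraic closure $\overline{\F}$, it lies in the Zariski closure of the tensors of rank at most $k$. This closure is the cone over the $k$-th secant variety of a Segre variety. Its equations are studied in algebraic geometry, complexity theory and phylogenetics \cite{LM04,BCS97,AR08}.

For an assignment $a=(a_1,\ldots,a_n)$ with $a_i\in\F^{d_i}$ and a set $S\subseteq[n]$, the \emph{restriction} $P_{S,a}$ is obtained by setting $x_i=a_i$ for all $i\notin S$. Draisma and Kuttler \cite{DK14} proved two finiteness theorems over infinite fields. There is a number $p_0(k)$ such that a tensor has border rank at most $k$ iff all its restrictions to $p_0(k)$ blocks do. There is also a number $d(k)$ such that these tensors are the common zeros of polynomials of degree at most $d(k)$. Neither number depends on $n$ or on the $d_i$.

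Their proof goes through Noetherianity up to symmetry and leaves two problems open. The first is to bound $p_0(k)$ and $d(k)$ explicitly. As they point out, an explicit $p_0(k)$ would turn their theorem into an algorithm. The second is to find a bound that does not depend on the characteristic, which they expected to exist. We solve both problems, by extending to matrices the method that Volkovich \cite{Vol14} used to characterize read-once formulae.

Throughout, $k\ge1$ is an integer, $p=k^2+2k$, and $\rho$ stands for either rank or border rank. Every statement about $\rho$ holds for both.

\begin{THEOREM}\label{T1}
Let $|\F|>3k$ and let $P$ be a tensor of order $n\ge p$ over $\F$. Then $\rho(P)\le k$ if and only if $\rho(P_{S,a})\le k$ for every assignment $a$ and every $S\subseteq[n]$ of size $p$.
\end{THEOREM}

For border rank, $p$ cannot be replaced by any number below $2k$. Over a field with at most $k$ elements, no function of $k$ can replace it. Over a large field, one random assignment is enough.

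\begin{THEOREM}\label{T2}
In the setting of Theorem~\ref{T1}, suppose that $\rho(P)>k$. Draw the coordinates of $a$ independently and uniformly from a finite set $V\subseteq\F$. Then, with probability at least $1-(k+1)n/|V|$, some $S$ of size $p$ satisfies $\rho(P_{S,a})>k$.
\end{THEOREM}

The first application is the degree bound. Like the theorem of \cite{DK14}, it is set-theoretic.

\begin{THEOREM}\label{T3}
For every field $\F$ and all $n,d_1,\ldots,d_n$, the tensors of border rank at most $k$ are the common zeros of polynomials over the prime field of degree at most
$p^{\,k(k+1)p}=2^{O(k^4\log k)}$.
\end{THEOREM}

The second application shrinks any tensor to an equivalent instance whose size is polynomial in $k$. Write $d=d_1+\cdots+d_n$ for the number of variables.

\begin{THEOREM}\label{T4}
Let $|\F|\ge 32p^2(k+1)n$. There is a randomized algorithm that evaluates a tensor $P$ at $O(k^7)$ non-adaptively chosen points, performs $\poly(k)\cdot d$ operations, and outputs a tensor $P^*$ described by $O(k^7)$ field elements. With probability at least $3/4$, we have $\rho(P^*)\le k$ iff $\rho(P)\le k$.

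If $P$ has $b$-bit integer coefficients, then whether $\rho(P)\le k$ over $\mathbb{C}$ can be decided from these evaluations in time $2^{\poly(k)}\cdot\poly(d,b)$, with error probability at most $1/4$.
\end{THEOREM}

\subsection{Techniques}

The idea of \cite{Vol14} is that the vanishing of a $2\times2$ determinant, the \emph{commutator} of two variables, detects a product structure. Moreover, a single low-degree polynomial $\Phi$ singles out assignments under which restrictions retain the structure of the whole. We use the same scheme with a $2\times 2$ block matrix and its Schur complement.

We grow a flattening of $P$, at most two blocks at a time, until its rank stops increasing. At that point all the matrix commutators vanish. Consequently, outside a core of fewer than $2k$ blocks, $P$ is a product of commuting matrices, one for each block. From these blocks we select $k+1$ disjoint \emph{layers}. Each has fewer than $k$ blocks, and its products span the matrices of all the blocks not yet selected.

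It remains to extend a decomposition from the core and the layers to all of $P$. For border rank, the decomposition has Laurent series coefficients and is correct only modulo $\varepsilon$. Multiplying it by further factors could therefore enlarge the error. We control the error with a module of rank at most $k$ over the power series ring, and show that at least two layers act on this module. One of them simulates the missing blocks, and the other certifies that the simulation stays correct under repeated multiplication.

\subsection{Related Work}

In characteristic zero, equations for all formats are known for $k=2$ \cite{LM04,Rai12} and $k=3$ \cite{Qi13}. For general $k$, Draisma and Kuttler give the explicit locality $2(k+1)\lfloor\log_2(k+1)\rfloor$ for the weaker property that all flattenings have rank at most $k$. Their passage from flattenings to border rank is not effective, and we know of no earlier explicit bound on $p_0(k)$ or $d(k)$ for general $k$. Finiteness theorems without explicit bounds are also known for Grassmannians \cite{DE18} and for Veronese varieties \cite{Sam17}.

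The test proposed in \cite{DK14} requires the value of $p_0(k)$, and its running time is polynomial in the number $d_1\cdots d_n$ of entries. For exact rank, reconstruction algorithms were developed in \cite{BSV21,PSV24,BS25}. The last of these is deterministic and runs in time $2^{\poly(k)}\poly(d)$ over $\mathbb{R}$ and $\mathbb{C}$. These works also restrict to few variables, but they rely on clustering the terms of an exact decomposition. The new features of Theorem~\ref{T4} are that it covers border rank and that its number of queries depends on $k$ alone.

Several of our tools have precedents. The scalar commutator is due to Shpilka and Volkovich \cite{SV10}. Commuting matrices arise from rank conditions in Strassen's equations \cite{Str83} and in flat extension theorems \cite{LM09,BCMT10}. Corollary~\ref{cor:bondy} is a linear analogue of Bondy's theorem \cite{Bon72} and sharpens a lemma of \cite{DK14}. Passing to the limit of a span, as our module does, underlies border apolarity \cite{BB21} and the unrestrictions of \cite{JJ26}. The algorithm borrows hashing from junta testing \cite{FKRSS04} and an interpolation formula from \cite{OT10}.

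\subsection{Organization}

Section~\ref{sec:pre} collects facts on decompositions and flattenings. Section~\ref{sec:comm} introduces the matrix commutator and derives a normal form. Theorems~\ref{T1} and~\ref{T2} are proved in Section~\ref{sec:main}, and Theorems~\ref{T3} and~\ref{T4} in Section~\ref{sec:app}. Section~\ref{sec:low} contains the lower bounds and the questions that remain.

\section{Preliminaries}\label{sec:pre}

For $S\subseteq[n]$ let $R_S=\bigotimes_{i\in S}\F^{d_i}$, with $R_\emptyset=\F$. We identify an assignment $y_S=(y_i)_{i\in S}$ with $\bigotimes_{i\in S}y_i\in R_S$. Assignments span $R_S$, and we extend multilinear functions of $y_S$ linearly to $R_S$.

Three operations do not increase $\rho$: fixing some but not all of the blocks, making a linear substitution within a block, and \emph{merging} a set $S$ of blocks into one block that ranges over $R_S$.

\subsection{Zeros of Polynomials}

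\begin{lemma}[\cite{Sch80,Zip79,Alo99}]\label{lem:sz}
Let $f$ be a non-zero polynomial over an extension of $\F$, and let $V\subseteq\F$ be finite and non-empty. Then $f$ vanishes on at most a fraction $\deg(f)/|V|$ of the points with coordinates in $V$. If $f$ has degree less than $|V|$ in each variable, then it is non-zero at one of these points.
\end{lemma}

\subsection{Decompositions}

To treat both notions of rank together, we use the following convention. For rank, put $\OO=\LL=\F$ and $\varepsilon=0$. For border rank, replace $\F$ by $\overline{\F}$ and put $\OO=\F[[\varepsilon]]$ and $\LL=\F((\varepsilon))$. For $\xi\in\LL$ and $c\in\F$, we write $\xi\equiv c$ if $\xi\in c+\varepsilon\OO$. Vectors in $\LL^k$ are multiplied coordinatewise, and $\tau:\LL^k\to\LL$ is the sum of the coordinates.

\begin{definition}[Decomposition]
A \emph{$k$-decomposition} of $P$ consists of $\F$-linear maps $w_i:\F^{d_i}\to\LL^k$ such that $\tau\big(w_1(y_1)\cdots w_n(y_n)\big)\equiv P(y)$ for every assignment $y$.
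\end{definition}

The next lemma is standard; see \cite[Chapter 20]{BCS97}.

\begin{lemma}\label{lem:dec}
We have $\rho(P)\le k$ iff $P$ has a $k$-decomposition.
\end{lemma}

\begin{proof}
For rank this is the definition. For border rank, let $\varphi:\F^N\to\F^{d_1\cdots d_n}$ send the coefficients of $kn$ linear forms to the corresponding sum of $k$ products. A $k$-decomposition is a point $w\in\LL^N$ with $\varphi(w)\equiv P$ coefficientwise. If $w$ exists, then every polynomial over $\F$ that vanishes on the image of $\varphi$ vanishes at $\varphi(w)$, and hence at $P$.

Conversely, the closure of the graph of $\varphi$ in $\mathbb{P}^N\times\F^{d_1\cdots d_n}$ projects onto the closure of the image. Take a point above $P$ and an irreducible curve through it that lies in the closure of the graph and meets the graph. The completed local ring of the normalized curve above this point is $\F[[\varepsilon]]$. Expanding the $N$ affine coordinates as Laurent series gives $w$.
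\end{proof}

\subsection{Flattenings}

\begin{definition}[Flattening]
Let $A,B\subseteq[n]$ be disjoint and let $C=[n]\setminus(A\cup B)$. The matrix $P[A,B]$ has a row for each monomial with one variable from every block of $A$, and a column for each such monomial for $B$. Its entry is the coefficient in $P$ of the product of the two monomials, which is a tensor in the blocks of $C$. We write $r(A,B)$ for its rank over the field of rational functions $\F(x)$.
\end{definition}

The empty set has the single monomial $1$, so $r(\emptyset,\emptyset)=1$ when $P\ne0$. For $i\in C$, every row of $P[A,B]$ is a combination of rows of $P[A\cup\{i\},B]$ with coefficients $x_{i,1},\ldots,x_{i,d_i}$. The same holds for columns, so $r$ is monotone in both arguments. When $C=\emptyset$ we have $r(A,B)\le\rho(P)$, since a product of linear forms gives a matrix of rank at most one and bounded matrix rank is a closed condition. Applying this to a restriction gives the following.

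\begin{observation}\label{obs:minor}
A $t\times t$ minor of $P[A,B]$ has degree at most $t$ in each block. If it is non-zero at $a$ and $A\cup B\neq\emptyset$, then $\rho(P_{A\cup B,a})\ge t$.
\end{observation}

\begin{lemma}\label{lem:const}
Suppose that $r(A\cup\{i\},B)=r(A,B)$ for every $i\in C$. Then the row space of $P[A,B]$ has a basis with entries in $\F$, and $r(A\cup C,B)=r(A,B)$. The symmetric statement holds for columns.
\end{lemma}

\begin{proof}
For each $i\in C$, the row space is contained in that of $P[A\cup\{i\},B]$ and has the same dimension, so the two are equal. The latter matrix does not involve $x_i$. Hence the reduced row echelon basis, which is unique, does not involve $x_i$. As this holds for every $i\in C$, the basis has entries in $\F$.

Each row of $P[A,B]$ is a combination of this basis, with its own entries in the pivot columns as coefficients. Extracting the coefficient of each monomial in the blocks of $C$ shows that the same basis spans the rows of $P[A\cup C,B]$.
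\end{proof}

\begin{corollary}\label{cor:bondy}
Let $f:R_S\to\F^q$ be a surjective linear map, where $q\ge1$. There is a set $Z\subseteq S$ of size at most $q-1$ with the following property. For every $G\subseteq S\setminus Z$ there is a non-zero polynomial $\Psi(x_G)$, of degree at most $q$ in each block, such that $f(R_{S\setminus G}\otimes b_G)=\F^q$ whenever $\Psi(b_G)\ne0$.
\end{corollary}

\begin{proof}
Regard $f$ as a tensor with an extra block of $q$ variables, indexed by $0$. Then $r(\emptyset,\{0\})=1$ and $r(S,\{0\})=q$. Start with $Z=\emptyset$. While $r(Z,\{0\})<q$, Lemma~\ref{lem:const} provides a block whose addition to $Z$ increases this rank. After at most $q-1$ additions the rank is $q$. By monotonicity $r(S\setminus G,\{0\})=q$, and we take $\Psi$ to be a non-zero $q\times q$ minor of this flattening.
\end{proof}

\section{The Matrix Commutator}\label{sec:comm}

Let $H$ be a square matrix whose entries are tensors in the blocks of a set $C$, with $\det H\ne0$. For distinct $i,j\in C$ we write $H(x_i,x_j)$, suppressing the other blocks.

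\begin{definition}[Matrix Commutator]
With fresh blocks of variables $y_i$ and $y_j$, put
\[
\Delta_{ij}H=H(y_i,y_j)-H(y_i,x_j)\,H(x_i,x_j)^{-1}H(x_i,y_j).
\]
\end{definition}

For a $1\times1$ matrix, $H\cdot\Delta_{ij}H$ is a homogeneous version of the commutator of \cite{SV10,Vol14}. As in that case, vanishing forces a factorization.

\begin{lemma}\label{lem:factor}
Suppose that $\Delta_{ij}H=0$ for all distinct $i,j\in C$, and that $\det H(a)\ne0$. Put $M_j(x_j)=H(a)^{-1}H_{\{j\},a}$, where the restriction is taken entrywise. Then $M_i(x_i)$ and $M_j(x_j)$ commute for $i\ne j$, and $H=H(a)\prod_{j\in C}M_j(x_j)$.
\end{lemma}

\begin{proof}
Fix $j$ and let $\Gamma=H^{-1}\cdot H|_{x_j=y_j}$. The equation $\Delta_{ij}H=0$ says that $\Gamma$ is unchanged when $x_i$ is replaced by the fresh block $y_i$. Thus $\Gamma$ involves only $x_j$ and $y_j$. In the identity $H\Gamma=H|_{x_j=y_j}$, set $x_i=a_i$ for all $i\ne j$. This gives $\Gamma=M_j(x_j)^{-1}M_j(y_j)$. Since $M_j(a_j)=\Id$, we may now set $x_j=a_j$ in the original identity. After renaming $y_j$, we obtain
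\[
H=H|_{x_j=a_j}\cdot M_j(x_j).
\]
Applying this to the blocks one after another gives the product formula, with the factors in any order. Setting all blocks other than $x_i$ and $x_j$ to $a$ then shows that $M_i$ and $M_j$ commute.
\end{proof}

Call a pair $(A,B)$ \emph{stable} if $r(A\cup A',B\cup B')=r(A,B)$ for all disjoint $A',B'\subseteq C$ with $|A'|,|B'|\le1$. Here, as before, $C=[n]\setminus(A\cup B)$.

\begin{proposition}[Normal Form]\label{prop:nf}
Let $P\neq0$, let $(A,B)$ be stable, and put $r=r(A,B)$. There is a non-zero polynomial $\Phi$, of degree at most $r$ in each block, such that for every assignment $a$ with $\Phi(a)\ne0$ we can write
\begin{equation}\label{eq:nf}
P=\alpha(x_A)^{\T}\Big(\prod_{j\in C}M_j(x_j)\Big)\beta(x_B).
\end{equation}
Here each of $\alpha$ and $\beta$ is a vector of $r$ tensors that are linearly independent over $\F$. Each $M_j$ is an $r\times r$ matrix of linear forms with $M_j(a_j)=\Id$, and $M_i(x_i)$ commutes with $M_j(x_j)$ for $i\ne j$.
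\end{proposition}

\begin{proof}
By Lemma~\ref{lem:const}, there are matrices $X$ and $Y$ over $\F$ whose columns and rows, respectively, are bases of the column space and the row space of $P[A,B]$. Take a left inverse $X'$ of $X$ and a right inverse $Y'$ of $Y$ over $\F$, and put $H=X'P[A,B]Y'$. Then $P[A,B]=XHY$, and $H$ is an $r\times r$ matrix of tensors in the blocks of $C$. It has rank $r$, so $\Phi=\det H$ is non-zero.

For distinct $i,j\in C$, the matrix
\[
\begin{pmatrix}H(x_i,x_j)&H(x_i,y_j)\\ H(y_i,x_j)&H(y_i,y_j)\end{pmatrix}
\]
is obtained from $P[A\cup\{i\},B\cup\{j\}]$ by taking linear combinations of rows and of columns over $\F(x,y)$. By stability, its rank is at most $r$. Its upper left block is invertible, so the Schur complement $\Delta_{ij}H$ is zero and Lemma~\ref{lem:factor} applies. If $\mu_A$ and $\mu_B$ are the vectors of monomials indexing $P[A,B]$, take $\alpha^{\T}=\mu_A^{\T}XH(a)$ and $\beta=Y\mu_B$.
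\end{proof}

\section{Main}\label{sec:main}

Until Theorem~\ref{thm:main}, assume that $|\F|>3k$, and fix a normal form \eqref{eq:nf} at an assignment $a$ with $r\le k$ and $A\cup B\ne\emptyset$. For $D\subseteq C$ put
\[
M_D(y_D)=\prod_{j\in D}M_j(y_j)\qquad\text{and}\qquad U(D)=M_D(R_D).
\]
Thus $U(D)$ is a linear space of matrices, and $U(\emptyset)=\F\cdot\Id$. Since $M_j(a_j)=\Id$, we have $U(D)\subseteq U(D\cup\{j\})$.

\begin{proposition}\label{prop:U}
For every $D\subseteq C$ we have $\rho(P_{A\cup B\cup D,a})\ge\dim U(D)$.
\end{proposition}

\begin{proof}
The restriction equals $\sum_{s,t}\alpha_s\beta_t\cdot M_D(x_D)_{s,t}$, and the $r^2$ tensors $\alpha_s\beta_t$ are linearly independent. So its flattening between $A\cup B$ and $D$ has rank $\dim U(D)$.
\end{proof}

\begin{definition}[Layers]
Pairwise disjoint, possibly empty sets $D_1,\ldots,D_{k+1}\subseteq C$ are \emph{layers} if
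\[
U(D_s)\,M_j(y_j)\subseteq U(D_s)
\]
for every $s$, every $j\in C\setminus(D_1\cup\cdots\cup D_s)$ and every $y_j\in\F^{d_j}$.
\end{definition}

The next lemma is the central step of the proof.

\begin{lemma}[Extension]\label{lem:ext}
Let $D_1,\ldots,D_{k+1}$ be layers and let $S=A\cup B\cup D_1\cup\cdots\cup D_{k+1}$. If $\rho(P_{S,a})\le k$, then $\rho(P)\le k$.
\end{lemma}

\begin{proof}
In the case of border rank we pass to $\overline{\F}$, which preserves the normal form and the layers. Let $(w_j)_{j\in S}$ be a $k$-decomposition of $P_{S,a}$. Delete every coordinate in which some $w_j$ is identically zero, as it contributes nothing. The maps now take values in $E=\LL^{k'}$ for some $k'\le k$. Put $w(y_S)=\prod_{j\in S}w_j(y_j)$.

\medskip\noindent\textbf{Step 1: Choosing two layers.}
Let $\Lambda\subseteq E$ be the $\OO$-module generated by $w(R_S)$. It is finitely generated, and it is non-zero because $P_{S,a}\ne0$. Hence it is free of some rank $q$ with $1\le q\le k$, and $w$ induces a surjection $R_S\to\Lambda/\varepsilon\Lambda\cong\F^q$. Corollary~\ref{cor:bondy} gives a set $Z$ of at most $k-1$ blocks. At least two of the $k+1$ layers avoid $Z$. Call them $D$ and $D'$, where $D$ is the earlier one, and put $G=D\cup D'$ and $J=S\setminus G$.

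Consider three non-zero polynomials in $x_G$: the polynomial $\Psi$ of Corollary~\ref{cor:bondy}, the product of all the coordinates of the $w_j(x_j)$ for $j\in G$, and $\det M_G(x_G)$. Each has degree at most $k$ in each block. Since $|\F|>3k$, Lemma~\ref{lem:sz} gives an assignment $b_G$ over $\F$ at which none of them vanishes. In particular, $w_j(b_j)$ and $M_j(b_j)$ are invertible for all $j\in G$.

For $f\in R_J$ put $v(f)=w(f\otimes b_G)$. These vectors span $\Lambda/\varepsilon\Lambda$. By Nakayama's lemma (or trivially, if $\varepsilon=0$),
\begin{equation}\label{eq:gen}
v(R_J)\text{ generates }\Lambda\text{ over }\OO .
\end{equation}

\noindent\textbf{Step 2: The two layers act on $\Lambda$.}
Define linear maps $N$ and $\tM$ on $R_D$ by
\[
N(y_D)=\prod_{j\in D}w_j(y_j)\,w_j(b_j)^{-1}\in E,\qquad \tM(y_D)=M_D(y_D)\,M_D(b_D)^{-1},
\]
and define them on $R_{D'}$ in the same way. For $f\in R_J$, $g\in R_D$ and $h\in R_{D'}$ we have $v(f)N(g)N(h)=w(f\otimes g\otimes h)\in\Lambda$. Taking $g=b_D$ and using \eqref{eq:gen}, we get
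\begin{equation}\label{eq:act}
\Lambda\, N(h)\subseteq\Lambda\qquad\text{for all }h\in R_{D'}.
\end{equation}

For $f\in R_J$, define a linear functional $\lambda_f$ on $r\times r$ matrices, depending linearly on $f$, by
\[
\lambda_{y_J}(X)=\alpha(y_A)^{\T}\,M_{J\cap C}(y_{J\cap C})\;X\;M_G(b_G)\,\beta(y_B).
\]
Matrices of different blocks commute, so \eqref{eq:nf} becomes
\begin{equation}\label{eq:P}
P(y)=\lambda_{y_J}\Big(\tM(y_D)\,\tM(y_{D'})\prod_{i\notin S}M_i(y_i)\Big).
\end{equation}
Set $y_i=a_i$ for $i\notin S$. Since $w$ decomposes $P_{S,a}$, linearity gives
\begin{equation}\label{eq:base}
\tau\big(v(f)N(g)N(h)\big)\equiv\lambda_f\big(\tM(g)\tM(h)\big)
\qquad(f\in R_J,\ g\in R_D,\ h\in R_{D'}).
\end{equation}

We also need two consequences of the definition of layers. The space $\tM(R_D)=U(D)M_D(b_D)^{-1}$ is closed under right multiplication by $M_j(y_j)$ for $j\in D'$. Being finite-dimensional, it is then closed under right multiplication by $M_j(b_j)^{-1}$ as well. Therefore
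\begin{equation}\label{eq:closed}
\tM(R_D)\,\tM(R_{D'})\subseteq\tM(R_D).
\end{equation}
Similarly, $\tM(R_{D'})$ is closed under right multiplication by $M_i(y_i)$ for $i\notin S$, and it contains $\Id$. So it contains every $M_i(y_i)$, and we can choose $\F$-linear maps $\sigma_i:\F^{d_i}\to R_{D'}$ with
\begin{equation}\label{eq:sim}
\tM(\sigma_i(y_i))=M_i(y_i)\qquad(i\notin S).
\end{equation}

\noindent\textbf{Step 3: The layer $D'$ can be used repeatedly.}
We claim that for all $t\ge0$, $f\in R_J$, $g\in R_D$ and $h_1,\ldots,h_t\in R_{D'}$,
\begin{equation}\label{eq:words}
\tau\big(v(f)N(g)N(h_1)\cdots N(h_t)\big)\equiv\lambda_f\big(\tM(g)\tM(h_1)\cdots\tM(h_t)\big).
\end{equation}
We use induction on $t$. The case $t=0$ is \eqref{eq:base} with $h=b_{D'}$. Let $t\ge1$. By \eqref{eq:closed} there is $g'\in R_D$ with $\tM(g')=\tM(g)\tM(h_1)$. Put $e=N(g)N(h_1)-N(g')$. By \eqref{eq:base} and the case $t=0$, we have $\tau(v(f')e)\in\varepsilon\OO$ for every $f'\in R_J$. By \eqref{eq:gen}, it follows that
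\[
\tau(\Lambda e)\subseteq\varepsilon\OO .
\]
The vector $v(f)N(h_2)\cdots N(h_t)$ lies in $\Lambda$ by \eqref{eq:act}. Hence replacing $N(g)N(h_1)$ by $N(g')$ changes the left side of \eqref{eq:words} by an element of $\varepsilon\OO$. The induction hypothesis for $g',h_2,\ldots,h_t$ now proves the claim.

\medskip\noindent\textbf{Step 4: Extending the decomposition.}
For $i\notin S$ define $w_i(y_i)=N(\sigma_i(y_i))$. By \eqref{eq:words}, \eqref{eq:sim} and \eqref{eq:P}, every assignment $y$ satisfies
\[
\tau\Big(\prod_{i=1}^n w_i(y_i)\Big)
=\tau\Big(v(y_J)N(y_D)N(y_{D'})\prod_{i\notin S}N(\sigma_i(y_i))\Big)\equiv P(y).
\]
This is a $k'$-decomposition of $P$, so $\rho(P)\le k$ by Lemma~\ref{lem:dec}.
\end{proof}

Combining the normal form with the Extension Lemma gives the statement behind Theorems~\ref{T1} and~\ref{T2}.

\begin{theorem}[Main]\label{thm:main}
Let $|\F|>3k$ and let $P$ be a tensor with $\rho(P)>k$. There is a non-zero polynomial $\Phi$, of degree at most $k+1$ in each block, such that for every assignment $a$ with $\Phi(a)\ne0$, some non-empty set $S$ of at most $p$ blocks satisfies $\rho(P_{S,a})>k$.
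\end{theorem}

\begin{proof}
Start with $A=B=\emptyset$. While $r(A,B)\le k$ and $(A,B)$ is not stable, add at most one block to each of $A$ and $B$ so that the rank increases. After $t$ steps we have $|A|+|B|\le2t$ and $r(A,B)\ge t+1$. The process ends in one of two ways.

\medskip\noindent\textbf{Case 1:} $r(A,B)>k$. At most $k$ steps were made. Let $\Phi$ be a non-zero $(k+1)\times(k+1)$ minor of $P[A,B]$. By Observation~\ref{obs:minor} we can take $S=A\cup B$, which has size at most $2k$.

\medskip\noindent\textbf{Case 2:} $(A,B)$ is stable and $r(A,B)\le k$. Here $|A|+|B|\le2k-2$. Take $\Phi$ from Proposition~\ref{prop:nf}, let $\Phi(a)\ne0$, and consider the normal form at $a$. We have $A\cup B\ne\emptyset$, since otherwise $r=1$ and $P$ is a product of linear forms.

Construct $D_1,\ldots,D_{k+1}$ in turn. Start with $D_s=\emptyset$, and add a block $j\in C\setminus(D_1\cup\cdots\cup D_s)$ to it as long as there is one with $U(D_s\cup\{j\})\ne U(D_s)$. At all times $|D_s|\le\dim U(D_s)-1$.

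Suppose that some $\dim U(D_s)$ exceeds $k$ during the construction. At the first such moment $|D_s|\le k$. By Proposition~\ref{prop:U} we can take $S=A\cup B\cup D_s$, which has size at most $3k-2\le p$.

Otherwise the construction produces layers of size at most $k-1$ each. Their union $S$ with $A\cup B$ has size at most $2k-2+(k+1)(k-1)\le p$. Since $\rho(P)>k$, Lemma~\ref{lem:ext} gives $\rho(P_{S,a})>k$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T1} and~\ref{T2}]
Restriction does not increase $\rho$. This gives one direction of Theorem~\ref{T1}. It also allows us to enlarge the set $S$ of Theorem~\ref{thm:main} to size exactly $p$. Now let $\rho(P)>k$. The polynomial $\Phi$ has degree at most $k+1<|\F|$ in each variable and total degree at most $(k+1)n$. By Lemma~\ref{lem:sz}, it is non-zero at some assignment over $\F$, and it vanishes at a random assignment from $V$ with probability at most $(k+1)n/|V|$.
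\end{proof}

\section{Applications}\label{sec:app}

Both applications also need to reduce the size of the blocks. This is done by a well-known argument, which also appears in \cite{DK14}. A \emph{slice} of $P$ at block $i$ is a tensor $P|_{x_i=y}$ with $y\in\F^{d_i}$.

\begin{lemma}\label{lem:compress}
Suppose that the slices of $P$ at block $i$ span a space of dimension $t$, and that the slices at $y^0,\ldots,y^k$ span a space of dimension $\min\{t,k+1\}$. Let $P'$ be obtained by substituting $x_i=\sum_{s=0}^k z_sy^s$, where $z$ is a new block. Then $\rho(P')\le k$ iff $\rho(P)\le k$.
\end{lemma}

\begin{proof}
If $t>k$, both tensors have a flattening of rank greater than $k$. Otherwise every slice is a combination of the chosen ones. Then $P$ is recovered from $P'$ by a linear substitution for $z$, so $\rho(P')=\rho(P)$.
\end{proof}

\subsection{Equations of Bounded Degree}

We use two facts over an algebraically closed field \cite{Hei83}. A set defined by at most $N$ equations of degree at most $\delta\geq1$ has at most $\delta^N$ irreducible components. An irreducible affine variety $X$ is the zero set of polynomials of degree at most $\deg X$.

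\begin{proof}[Proof of Theorem~\ref{T3}]
We work over $\overline{\F}$. Let $X$ be the variety of tensors of border rank at most $k$ with $\min\{n,p\}$ blocks of $k+1$ variables each. It is the closure of the image of a polynomial map $\varphi$ of degree at most $p$ in at most $N=k(k+1)p$ variables. Intersecting $X$ with $\dim X\le N$ generic affine hyperplanes gives $\deg X$ points, all in the image of $\varphi$. Their preimage has at least $\deg X$ components and is defined by at most $N$ equations of degree at most $p$. So $\deg X\le p^N$, and $X$ is defined in degree at most $p^N$.

Consider all the maps that restrict a tensor to $\min\{n,p\}$ blocks and then substitute linear forms in $k+1$ new variables in each block. By Theorem~\ref{T1} and Lemma~\ref{lem:compress}, $P$ has border rank at most $k$ iff all these maps send it into $X$. The maps are linear in the coefficients of $P$. Pulling back the equations of $X$ therefore gives defining equations of degree at most $p^N$.

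Finally, the polynomials of degree at most $p^N$ that vanish on all sums of $k$ products are the solutions of a linear system with integer coefficients. So they have a basis over the prime field.
\end{proof}

Draisma and Kuttler use \cite{AR08} to deduce a degree bound for the $k$-state general Markov model on an arbitrary tree. Theorem~\ref{T3} makes that bound explicit as well.

\subsection{Testing Border Rank}

Put $m=4p^2$ and fix $V\subseteq\F$ of size $8m(k+1)n$. The rows and columns of the matrices below are indexed by $0,\ldots,k$, and $e_0$ is the first unit vector.

\medskip
\begin{algorithm}[H]
\KwIn{$k$ and oracle access to a tensor $P$.}
Place each block, independently and uniformly, in one of the groups $1,\ldots,m$\;
Draw independent uniform assignments $a^0,\ldots,a^k$ with coordinates in $V$\;
For $g\in[m]$ and $0\le s,i,t\le k$, let $T_{g,i}[s,t]$ be the value of $P$ at the point that agrees with $a^s$ on the groups before $g$, with $a^i$ on group $g$, and with $a^t$ on the groups after $g$\;
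For $g<m$, put $H_g[s,t]=T_{g,s}[s,t]$\;
If some $H_g$ has rank $k+1$, output the identity matrix of size $k+1$ and stop\;
For $g<m$, compute a matrix $H_g^+$ with $H_gH_g^+H_g=H_g$\;
Output these matrices, as a description of the tensor $P^*$ with coefficients
$P^*_{i_1,\ldots,i_m}=e_0^{\T}\,T_{1,i_1}H_1^+T_{2,i_2}\cdots H_{m-1}^+T_{m,i_m}\,e_0$\;
\caption{Reduction to an Instance of Size $\poly(k)$}
\end{algorithm}
\medskip

\begin{proof}[Proof of Theorem~\ref{T4}]
The algorithm makes $m(k+1)^3=O(k^7)$ queries, and its remaining work is linear algebra on matrices of size $k+1$. Let $P'$ be obtained from $P$ by merging each group into one block. Let $P''$ be obtained from $P'$ by the substitution of Lemma~\ref{lem:compress} in every group, using the parts of $a^0,\ldots,a^k$ in that group. Thus $P''_{i_1,\ldots,i_m}$ is the value of $P$ at the point that agrees with $a^{i_g}$ on group $g$ for all $g$. Consider three events.

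\begin{enumerate}
\item \emph{$\rho(P')\le k$ iff $\rho(P)\le k$.} This always holds if $\rho(P)\le k$. Otherwise, fix $S$ and $a$ as in Theorem~\ref{thm:main}. Except with probability $\binom p2/m\le1/8$, the blocks of $S$ fall into distinct groups. Then $P_{S,a}$ is obtained from $P'$ by linear substitutions and by fixing blocks, so $\rho(P')>k$.

\item \emph{$\rho(P'')\le k$ iff $\rho(P')\le k$.} Fix the groups and make the substitutions one at a time. Suppose that the current group has $n_g$ blocks, and condition on the earlier groups. Since assignments span the merged block, the hypothesis of Lemma~\ref{lem:compress} holds outside the zeros of a non-zero minor of degree at most $(k+1)n_g$. By Lemma~\ref{lem:sz}, the total failure probability is at most $(k+1)n/|V|$.

\item \emph{Each $H_g$ has rank $\min\{r_g,k+1\}$}, where $r_g$ is the rank of the flattening of $P$ between the first $g$ groups and the rest. The rows and the columns of $H_g$ are sampled using disjoint sets of random coordinates, so some minor of this size is a non-zero polynomial in them. Its degree is at most $(k+1)n$. The failure probability is at most $(m-1)(k+1)n/|V|$.
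\end{enumerate}

All three events hold with probability at least $3/4$, and we assume that they do. If some $H_g$ has rank $k+1$, then $\rho(P)>k$ and the output is correct. Otherwise we show that $P^*=P''$.

Fix $g<m$, and let $y$ and $z$ be assignments to the first $g$ groups and to the rest. Write $P(y,z)=\phi(y)^{\T}\psi(z)$ with vectors of length $r_g$. Then $H_g=XY$, where $X$ has rows $\phi(a^s_{\le g})^{\T}$ and $Y$ has columns $\psi(a^t_{>g})$. Both have rank $r_g$, so $H_gH_g^+H_g=H_g$ implies $YH_g^+X=\Id$. Hence
\[
P(y,z)=u_g(y)\,H_g^+\,\big(P(a^s_{\le g},z)\big)_{s},
\]
where $u_g(y)$ is the row vector $\big(P(y,a^t_{>g})\big)_{t}$. Taking $z=(a^i_{g+1},a^t_{>g+1})$ for each $t$ gives
\[
u_{g+1}(y,a^i_{g+1})=u_g(y)\,H_g^+\,T_{g+1,i}.
\]
Here the subscripts of $a$ refer to groups. Also $u_1(a^i_1)=e_0^{\T}T_{1,i}$, and every entry of $u_m(y)$ equals $P(y)$. Induction on $g$ now gives $P^*=P''$.

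For the last assertion, take $V=\{1,\ldots,8m(k+1)n\}$ and compute all the coefficients of $P^*$. There are at most $(k+1)^m$ of them, and each is a rational number with $\poly(k,d,b)$ bits. Let $\varphi$ parametrize the sums of $k$ complex products in this format, using $\poly(k)$ real variables. The Zariski and Euclidean closures of its image coincide. So $P^*$ has border rank at most $k$ iff
\[
\forall\eta\ \exists w:\quad \eta\le0\ \text{ or }\ \|P^*-\varphi(w)\|^2<\eta,
\]
and it has rank at most $k$ iff $\exists w:\|P^*-\varphi(w)\|^2=0$. By \cite{Ren92}, a sentence over the reals with two blocks of quantifiers, $N$ variables, and a constant number of polynomials of degree at most $\delta\geq2$ with $\ell$-bit integer coefficients can be decided in time $\delta^{\poly(N)}\poly(\ell)$. Here $N$ and $\delta$ are $\poly(k)$, which gives the stated running time.
\end{proof}

\section{Lower Bounds \& Discussion}\label{sec:low}

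Both lower bounds use the tensor
\[
Q=\sum_{l=0}^k\ \prod_{i=1}^n\ell_l(x_i),
\]
where $n\ge2k$ and $\ell_0,\ldots,\ell_k$ are non-zero, pairwise non-proportional linear forms. The $k+1$ products over any $k$ or more blocks are linearly independent. Indeed, to isolate the $l$-th product, use one block for each $l'\ne l$ to annihilate $\ell_{l'}$ but not $\ell_l$. Hence $Q$ has a flattening of rank $k+1$, and $\rho(Q)=k+1$.

\subsection{Lower Bound on the Locality}

\begin{lemma}
Let $|\F|>k$. There is a tensor of order $2k$ and border rank $k+1$ all of whose restrictions to $2k-1$ blocks have border rank at most $k$.
\end{lemma}

\begin{proof}
Take $Q$ with $n=2k$ and $\ell_l(x_i)=x_{i,1}+t_lx_{i,2}$ for distinct $t_l\in\F$. In a restriction to $2k-1$ blocks, the coefficient of a monomial depends only on the number $e$ of its variables of the form $x_{i,2}$. The tensors with this property form a space of dimension $2k$. The sums $\sum_{l=1}^kc_l\prod_i(x_{i,1}+s_lx_{i,2})$ are the image of the map $(c,s)\mapsto\big(\sum_lc_ls_l^e\big)_{0\le e<2k}$ into this space. Its Jacobian is the confluent Vandermonde determinant $\pm\prod_lc_l\prod_{l<l'}(s_l-s_{l'})^4$, which is non-zero in every characteristic. So the image is dense over $\overline{\F}$.
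\end{proof}

\subsection{Lower Bound on the Field Size}

The following example is modelled on the one given over $\F_2$ in \cite{Vol14}.

\begin{lemma}
Let $|\F|\le k$ and $n\ge2k$. There is a tensor $Q$ of order $n$ with $\rho(Q)=k+1$ such that fixing any one block to a vector over $\F$ leaves a tensor of rank at most $k$.
\end{lemma}

\begin{proof}
Use blocks of $k+1$ variables. Up to scaling, there are $|\F|+1\le k+1$ non-zero linear forms in the first two variables. Include all of them among the $\ell_l$, and take other variables for the rest. Every vector over $\F$ is annihilated by one of these forms, so fixing a block removes a term of $Q$.
\end{proof}

\subsection{Open Questions}

The field size in Theorem~\ref{T1} is optimal up to a factor of three, but we have not determined the optimal locality. Our bounds are $2k\le p_0(k)\le k^2+2k$. The quadratic term arises because each of the $k-1$ exceptional blocks in Lemma~\ref{lem:ext} may spoil a whole layer. Is $p_0(k)=O(k)$?

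It is also natural to ask for an effective version of the theorem of Draisma and Eggermont \cite{DE18} on secant varieties of Grassmannians. Our argument does not apply directly, since even a decomposable alternating tensor can have flattenings of large rank.

\begin{thebibliography}{FKRSS04}\small

\bibitem[Alo99]{Alo99} N.~Alon. Combinatorial Nullstellensatz. \emph{Combin. Probab. Comput.} 8, 1999.

\bibitem[AR08]{AR08} E.~Allman and J.~Rhodes. Phylogenetic ideals and varieties for the general Markov model. \emph{Adv. Appl. Math.} 40, 2008.

\bibitem[BB21]{BB21} W.~Buczy\'nska and J.~Buczy\'nski. Apolarity, border rank, and multigraded Hilbert scheme. \emph{Duke Math. J.} 170, 2021.

\bibitem[BCMT10]{BCMT10} J.~Brachat, P.~Comon, B.~Mourrain and E.~Tsigaridas. Symmetric tensor decomposition. \emph{Linear Algebra Appl.} 433, 2010.

\bibitem[BCS97]{BCS97} P.~B\"urgisser, M.~Clausen and M.~A.~Shokrollahi. \emph{Algebraic Complexity Theory}. Springer, 1997.

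\bibitem[Bon72]{Bon72} J.~A.~Bondy. Induced subsets. \emph{J. Combin. Theory Ser. B} 12, 1972.

\bibitem[BS25]{BS25} V.~Bhargava and D.~Shringi. Faster \& deterministic FPT algorithm for worst-case tensor decomposition. \emph{ICALP}, 2025.

\bibitem[BSV21]{BSV21} V.~Bhargava, S.~Saraf and I.~Volkovich. Reconstruction algorithms for low-rank tensors and depth-3 multilinear circuits. \emph{STOC}, 2021.

\bibitem[DE18]{DE18} J.~Draisma and R.~Eggermont. Pl\"ucker varieties and higher secants of Sato's Grassmannian. \emph{J. Reine Angew. Math.} 737, 2018.

\bibitem[DK14]{DK14} J.~Draisma and J.~Kuttler. Bounded-rank tensors are defined in bounded degree. \emph{Duke Math. J.} 163(1):35--63, 2014.

\bibitem[FKRSS04]{FKRSS04} E.~Fischer, G.~Kindler, D.~Ron, S.~Safra and A.~Samorodnitsky. Testing juntas. \emph{J. Comput. Syst. Sci.} 68, 2004.

\bibitem[Hei83]{Hei83} J.~Heintz. Definability and fast quantifier elimination in algebraically closed fields. \emph{Theoret. Comput. Sci.} 24, 1983.

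\bibitem[JJ26]{JJ26} J.~Jagie{\l}{\l}a and J.~Jelisiejew. Unrestrictions and concise secant varieties. arXiv:2604.24879, 2026.

\bibitem[LM04]{LM04} J.~M.~Landsberg and L.~Manivel. On the ideals of secant varieties of Segre varieties. \emph{Found. Comput. Math.} 4, 2004.

\bibitem[LM09]{LM09} M.~Laurent and B.~Mourrain. A generalized flat extension theorem for moment matrices. \emph{Arch. Math.} 93, 2009.

\bibitem[OT10]{OT10} I.~Oseledets and E.~Tyrtyshnikov. TT-cross approximation for multidimensional arrays. \emph{Linear Algebra Appl.} 432, 2010.

\bibitem[PSV24]{PSV24} S.~Peleg, A.~Shpilka and B.~L.~Volk. Tensor reconstruction beyond constant rank. \emph{ITCS}, 2024.

\bibitem[Qi13]{Qi13} Y.~Qi. Equations for the third secant variety of the Segre product of $n$ projective spaces. arXiv:1311.2566, 2013.

\bibitem[Rai12]{Rai12} C.~Raicu. Secant varieties of Segre--Veronese varieties. \emph{Algebra Number Theory} 6, 2012.

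\bibitem[Ren92]{Ren92} J.~Renegar. On the computational complexity and geometry of the first-order theory of the reals, I--III. \emph{J. Symbolic Comput.} 13, 1992.

\bibitem[Sam17]{Sam17} S.~Sam. Ideals of bounded rank symmetric tensors are generated in bounded degree. \emph{Invent. Math.} 207, 2017.

\bibitem[Sch80]{Sch80} J.~T.~Schwartz. Fast probabilistic algorithms for verification of polynomial identities. \emph{J. ACM} 27, 1980.

\bibitem[Str83]{Str83} V.~Strassen. Rank and optimal computation of generic tensors. \emph{Linear Algebra Appl.} 52/53, 1983.

\bibitem[SV10]{SV10} A.~Shpilka and I.~Volkovich. On the relation between polynomial identity testing and finding variable disjoint factors. \emph{ICALP}, 2010.

\bibitem[Vol14]{Vol14} I.~Volkovich. Characterizing arithmetic read-once formulae. arXiv preprint, 2014.

\bibitem[Zip79]{Zip79} R.~Zippel. Probabilistic algorithms for sparse polynomials. \emph{EUROSAM}, 1979.

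\end{thebibliography}

\end{document}
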